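\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[vmargin=3.2cm,hmargin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}

\title{\textbf{A Bangert--Hingston Theorem for Arbitrary Infinite Fundamental Groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q$ be a closed manifold of dimension at least two with infinite fundamental group, and let $\Sigma\subseteq T^*Q$ be a convex hypersurface, for instance the unit cosphere bundle of a Riemannian metric. We show that $\Sigma$ has infinitely many closed Reeb orbits, with upper exponential growth rate at least the volume entropy, unless the universal cover contains strips of minimizing geodesics of every width. If the first Betti number is positive and there are only finitely many closed orbits, such strips occur along a single closed geodesic.
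\end{abstract}

\section{Introduction}

Bangert and Hingston \cite{BH84} proved that a closed Riemannian manifold $Q$ with $\dim Q\geq 2$ and $\pi_1(Q)\cong\Z$ has infinitely many closed geodesics. Pellegrini \cite{Pel22} obtained a version for non-degenerate starshaped hypersurfaces $\Sigma\subseteq T^*Q$, assuming that $Q$ has a circle action whose orbits are non-zero in real homology. Fernandes and Pering \cite{FP26} removed the non-degeneracy and replaced the action by a condition on the Chas--Sullivan product.

Behind these results lies the question of whether an infinite fundamental group alone forces infinitely many closed orbits. It is open even for Riemannian metrics. After the recent work on spheres \cite{Ope26a} and on finite fundamental groups \cite{Fin26,Sol26}, it is the remaining case of the closed geodesic problem. The answer is known to be positive for solvable groups \cite{Tai85}, for residually finite groups (see \cite[Section 1.1]{DX26}), and for generic metrics if $b_1(Q)>0$ \cite{CM24}. Each of these results restricts the group. In general one does not know that there are infinitely many conjugacy classes up to powers \cite{RT22}, and there need not be any element of infinite order \cite{Ope26b}.

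We prove a result that applies to every infinite fundamental group. Let $\Sigma$ be convex, so that its Reeb flow is the geodesic flow of a Finsler metric, and let $X$ be the universal cover of $Q$. A \textbf{line} is a unit speed geodesic $c\colon\R\to X$ that minimizes length on every compact interval. A \textbf{strip} along $c$ is a set of lines that contains $c$ and is compact and connected for locally uniform convergence. Its \textbf{width} is the supremum of the distances from points on its lines to $c(\R)$. We write $\mathcal N_\Sigma(T)$ for the number of geometrically distinct closed Reeb orbits of period at most $T$, and $h_{\mathrm{vol}}$ for the volume entropy.

\begin{maintheorem}
Let $Q$ be a closed connected manifold of dimension $n\geq2$ with infinite fundamental group, and let $\Sigma\subseteq T^*Q$ be a convex hypersurface. Assume that for some $R>0$ there is no strip of width $R$. Then $\Sigma$ has infinitely many geometrically distinct closed Reeb orbits, and
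$$\limsup_{T\to\infty}\frac{\log\mathcal N_\Sigma(T)}{T}\geq h_{\mathrm{vol}}.$$
\end{maintheorem}

No non-degeneracy, genericity or curvature assumption is made. Together with \cite{Fin26,Sol26}, the theorem shows that any counterexample to the Riemannian closed geodesic conjecture contains strips of every width. The hypothesis holds, for example, if the flow is expansive on the set of globally minimizing orbits. It places no restriction on the fundamental group; see Section \ref{sec:examples}.

If $b_1(Q)>0$, the strips can be located. Let $\phi\colon\pi_1(Q)\to\R$ be a non-zero homomorphism. A closed geodesic is \textbf{$\phi$-minimal} if it maximizes the ratio of $\phi$ to length among all loops. These are the minimal closed geodesics of Aubry--Mather theory \cite{Ban90}.

\begin{theorem}\label{thm:betti}
Let $Q$ be a closed connected manifold of dimension $n\geq2$, and let $\Sigma\subseteq T^*Q$ be convex with finitely many closed Reeb orbits. Then for every $\phi\neq0$ there is a $\phi$-minimal closed geodesic whose lifts carry strips of every width. In particular, this orbit is not an isolated invariant set, and so it is not hyperbolic.
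\end{theorem}

Here is an outline of the proof of the Main Theorem. We look for \emph{local} minimizers of length, which may all be homotopic to iterates of a few loops. The \textbf{Trapping Lemma} says that a deformation through almost minimizing curves cannot move far without producing a strip of width $R$ in the limit. We apply it to two kinds of loops.

The loops of the first kind come from minimizing segments that almost return \emph{together with a calibrating function}. That function bounds the length of nearby loops from below, and a \textbf{Closing Lemma} follows. It gives the growth estimate. If there are only finitely many closed geodesics, it also shows that every ray ends up near a periodic line. The loops of the second kind then travel around a cycle of distinct periodic lines and almost minimize a renormalized length. They are trapped too, and shortening them produces a new closed geodesic.

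The Closing Lemma extends an argument of Ma\~n\'e \cite[Theorem F]{Man96}, in which a closed one-form is the calibration. The renormalized length is modelled on Mather's barrier functions \cite{Mat93}. Section \ref{sec:parallel} adapts arguments from \cite{Ban80,BTZ81,BH84}. The hypothesis on strips is related to continuum-wise expansiveness \cite{Kat93}. In non-positive curvature, results of this type go back to Ballmann \cite{Bal82} and Knieper \cite{Kni83}.

The closest predecessor of Theorem \ref{thm:betti} is due to Contreras and Mazzucchelli \cite{CM24}, who perturb the metric to give a minimal closed geodesic a transverse homoclinic. Theorem \ref{thm:betti} needs neither a perturbation nor transversality.

\begin{remark}
We do not settle the closed geodesic problem. Strips of every width do occur, for instance on flat tori, and our method says nothing about such metrics when $\pi_1(Q)$ is arbitrary. Convexity is also essential, since we work with minimizers throughout.
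\end{remark}

\section{Reeb Orbits and Minimizing Geodesics}

Let $Q$ be closed and connected of dimension $n\geq2$. A starshaped hypersurface $\Sigma\subseteq T^*Q$ is called \textbf{convex} if each fibre $\Sigma_q$ has positive definite second fundamental form. Then $F(v)=\max_{p\in\Sigma_q}p(v)$ is a Finsler metric, possibly irreversible. Reeb orbits correspond to unit speed geodesics, and periods to lengths.

Let $G=\pi_1(Q)$ act on the universal cover $X$, and let $d$ be the Finsler distance on $X$. For a base point $o$ we have
$$h_{\mathrm{vol}}=\limsup_{T\to\infty}\tfrac1T\log\#\{g\in G\mid d(o,go)\leq T\}.$$
Fix a Riemannian metric on $Q$ with $|v|\leq F(v)\leq\kappa|v|$, and let $\rho$ be its distance on $X$. Then
$$|d(x,y)-d(x',y')|\leq\kappa\rho(x,x')+\kappa\rho(y,y').$$

\begin{convention}
Distances, neighbourhoods and widths refer to $\rho$. Speeds and the length $\ell$ refer to $F$. Curves are of class $H^1_{\mathrm{loc}}$. \emph{Segments} and \emph{rays} are defined like lines, on compact intervals and on $[0,\infty)$ respectively.
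\end{convention}

The \textbf{action} of a curve on $[s,t]$ is
$$\A(c;s,t)=\frac12\int_s^t\big(F(\dot c)^2+1\big)=\ell(c|_{[s,t]})+\frac12\int_s^t\big(F(\dot c)-1\big)^2 .$$
For $g\in G$ and $T>0$ put
$$\Lambda_{g,T}=\{c\colon\R\to X\mid c(t+T)=gc(t)\}.$$
On this space, $\A(c)$ and $\ell(c)$ are taken over one period. It covers a component of $H^1(\R/T\Z,Q)$, where $\A$ satisfies the Palais--Smale condition and the usual deformation lemmas hold \cite{Mer77}. The critical points are the constant speed geodesics, including the constant curves.

\begin{lemma}\label{lem:descent}
For $c\in\Lambda_{g,T}$ and $b>\A(c)$, there is a path in $\{\A<b\}$ from $c$ to a critical point.
\end{lemma}

\begin{proof}
Project $c$ to the loop space of $Q$. By the Palais--Smale condition, $\A$ attains its infimum on the path component of $\{\A<b\}$ containing this loop. Lift a path to a minimizer.
\end{proof}

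A function $u\colon X\to\R$ is \textbf{dominated} if $u(y)-u(x)\leq d(x,y)$ for all $x,y$. Such a function is $\kappa$-Lipschitz. It \textbf{calibrates} a unit speed curve $c$ if $u(c(t))-t$ is constant. A segment starting at $x$ is calibrated by $d(x,\cdot)$, and a ray $c$ by $\lim_{t\to\infty}(t-d(\cdot,c(t)))$. The \textbf{excess}
$$e_u(c;s,t)=\A(c;s,t)-u(c(t))+u(c(s))$$
is non-negative and additive under subdivision. By the Cauchy--Schwarz inequality, $e_u(c;s,t)\leq C$ implies
\begin{equation}\label{eq:excess}
\big|\ell(c|_{[s,t]})-(t-s)\big|,\ \ \big|u(c(t))-u(c(s))-(t-s)\big|\ \leq\ C+\sqrt{2C(t-s)}.
\end{equation}

\begin{definition}
Let $0<\varepsilon\leq1/2$. A curve $c\colon\R\to X$ is \textbf{$\varepsilon$-straight} if
$$\A(c;s,t)\leq d(c(s),c(t))+\varepsilon\qquad\text{whenever }0\leq t-s\leq1/\varepsilon.$$
\end{definition}

For such $s,t$, the estimate \eqref{eq:excess} with $u=d(c(s),\cdot)$ gives
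\begin{equation}\label{eq:straight}
|d(c(s),c(t))-(t-s)|\leq\varepsilon+\sqrt{2\varepsilon(t-s)}\leq2 .
\end{equation}
Straight curves have bounded action on unit intervals, so they are equicontinuous. Hence, if $\varepsilon_j\to0$, any sequence of $\varepsilon_j$-straight curves with bounded initial points has a subsequence converging to a line.

\section{Trapping and Closing}

\subsection{Preliminaries}

Let $c,c'\in\Lambda_{g,T}$. We say that $c'$ \textbf{follows} $c$ at distance $r$ if there is a continuous $\sigma\colon\R\to\R$ with
$$\sigma(t+T)=\sigma(t)+T,\qquad \rho\big(c'(t),c(\sigma(t))\big)\leq r\quad\text{for all }t.$$

\begin{lemma}\label{lem:time}
In this situation let $C=2\kappa r+4$, and let $c,c'$ be $\varepsilon$-straight with $\varepsilon\leq1/(10C)$. Then $\sigma(t+v)>\sigma(t)$ for all $v>C$. For $|v|\leq1/(2\varepsilon)$ we have
$$|\sigma(t+v)-\sigma(t)-v|\leq2C,\qquad \rho\big(c'(t+v),c(\sigma(t)+v)\big)\leq r+2C+2 .$$
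\end{lemma}

\begin{proof}
Put $\Delta(t,v)=\sigma(t+v)-\sigma(t)$. If $v$ and $\Delta$ both lie in $[0,1/\varepsilon]$, then \eqref{eq:straight} gives $|\Delta-v|\leq C$. So $\Delta$ has no zero on the connected set $\R\times(C,1/\varepsilon]$. It is positive there because $\sigma(t)\to\infty$. By subdivision it is positive for all $v>C$.

Likewise, $\Delta$ cannot reach $1/\varepsilon$ while $0\leq v\leq1/(2\varepsilon)$. Thus $|\Delta-v|\leq C$ for $C<v\leq1/(2\varepsilon)$. For $0\leq v\leq C$, use $\Delta(t,v)=\Delta(t-2C,v+2C)-\Delta(t-2C,2C)$. Negative $v$ is handled by exchanging the two times. The last inequality follows from \eqref{eq:straight}.
\end{proof}

\subsection{The Trapping Lemma}

To $R>0$ we associate the constants
\begin{equation}\label{eq:constants}
J=2\kappa(R+2)+2,\quad R'=R+J+2,\quad C'=2\kappa R'+4,\quad R_0=R'+2C'+2 .
\end{equation}
An \textbf{axis} is a line belonging to some $\Lambda_{g,T}$.

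\begin{lemma}[Trapping Lemma]\label{lem:trap}
Assume that there is no strip of width $R$. Then there is $\varepsilon_0\in(0,1/(10C')]$ with the following property. Let $(c_\tau)_{\tau\in[0,1]}$ be a path in some $\Lambda_{g,T}$ such that every $c_\tau$ which follows $c_0$ at distance $R'$ is $\varepsilon_0$-straight. Then all $c_\tau$ follow $c_0$ at distance $R'$.

If one only considers paths for which $c_0$ is a $G$-translate of a fixed axis $a$, traversed forwards at constant speed, it suffices that there is no strip of width $R$ along $a$.
\end{lemma}

\begin{proof}
Suppose that the property fails for some path and some $\varepsilon\leq1/(10C')$. Write $c=c_0$. This curve follows itself, so it is $\varepsilon$-straight.

\emph{Step 1: a tube around $c$.} The curve $c$ may come back close to itself, so we unroll its neighbourhood. Let $B_s$ be the open ball of radius $R+2$ around $c(s)$. By \eqref{eq:straight},
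\begin{equation}\label{eq:gap}
B_s\cap B_{s'}\neq\emptyset\ \text{ and }\ |s-s'|\leq1/\varepsilon\quad\Longrightarrow\quad|s-s'|\leq J .
\end{equation}
Glue $B_s$ to $B_{s'}$ along their intersection whenever $|s-s'|\leq J$. This is an equivalence relation by \eqref{eq:gap}, since $2J\leq1/\varepsilon$. We obtain a Hausdorff space $Y$ with a local homeomorphism $Y\to X$. Write $[x,s]\in Y$ for the class of $x\in B_s$.

Define $\delta[x,s]=\min_{|s'-s|\leq J}\rho(x,c(s'))$. Let $\bar s[x,s]$ be the mean of $s'\in[s-J,s+J]$ with respect to the weight $(R+2-\rho(x,c(s')))_+$. Both functions are well defined and continuous on $Y$. We have $|\bar s[x,s]-s|\leq J$ for every representative, so
$$\delta[x,s]\leq R\quad\Longrightarrow\quad\rho\big(x,c(\bar s[x,s])\big)\leq R'.$$
The map $[x,s]\mapsto[gx,s+T]$ preserves $\delta$ and adds $T$ to $\bar s$.

Lift $c$ to $\hat c_0(t)=[c(t),t]$. A point $[x,s]$ with $\delta\leq R$ lies in a chart containing the open ball of radius $2$ around $x$. The homotopy is uniformly continuous, so it lifts to equivariant curves $\hat c_\tau$ as long as $\delta\circ\hat c_\tau\leq R$. For these $\tau$, the curve $c_\tau$ follows $c$ at distance $R'$ by means of $\sigma_\tau=\bar s\circ\hat c_\tau$, and so it is $\varepsilon$-straight. Since the property fails, there is a first $\tau^*$ for which $\delta(\hat c_{\tau^*}(t^*))=R$ at some time $t^*$.

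\emph{Step 2: a connected family.} Put $s^*=\sigma_{\tau^*}(t^*)$. Let $Z$ be the set of pairs $(\tau,t)$ with $\tau\leq\tau^*$ and $t$ in the convex hull of $\sigma_\tau^{-1}(s^*)$. This set is compact and its fibres over $[0,\tau^*]$ are non-empty intervals, so it is connected. By Lemma \ref{lem:time}, the fibres have length at most $C'$. The same lemma and \eqref{eq:gap} give:
\begin{enumerate}[(a)]
\item for $(\tau,t)\in Z$ and $|v|\leq1/(2\varepsilon)-C'$, the point $c_\tau(t+v)$ is within $R$ of some $c(s')$ with $|s'-s^*-v|\leq3C'+J$;
\item $\rho(c_{\tau^*}(t^*),c(s'))\geq R$ whenever $|s'-s^*|\leq1/\varepsilon-J$.
\end{enumerate}
After applying an element of $G$, the point $c(s^*)$ lies in a fixed compact set. Let
$$S_\varepsilon=\{c_\tau(t+\cdot)\mid(\tau,t)\in Z\}.$$

\emph{Step 3: the limit.} Suppose that the property fails for a sequence $\varepsilon\to0$. The sets $S_\varepsilon$ are compact and connected. By (a) and the Arzel\`a--Ascoli theorem, they lie in one compact subset of $C(\R,X)$. Along a subsequence, $c(s^*+\cdot)$ converges to a line $c_\infty$, and $S_\varepsilon$ converges in the Hausdorff sense to a compact connected set $S$ of lines.

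Taking $\tau=0$ shows that $S$ contains a time shift of $c_\infty$. By (a), its width is at most $R$, and by (b) it is at least $R$. This is a contradiction. In the second situation, $c_\infty$ is a time shift of a $G$-translate of $a$, so we obtain a strip of width $R$ along $a$.
\end{proof}

\subsection{The Closing Lemma}

\begin{proposition}[Closing Lemma]\label{prop:closing}
Assume that there is no strip of width $R$, and let $0<\varepsilon\leq\varepsilon_0$. Then there are $T_0>0$ and a finite colouring of the pairs $(x,u)$, with $x\in X$ and $u$ dominated, such that the following holds.

Let $c\colon[0,T]\to X$ be calibrated by $u$, with $T\geq T_0$, and let $(c(0),u)$ and $(c(T),u)$ have the same colour. Then there are $g\in G$ with $\rho(c(T),gc(0))\leq1$, a number $T'>0$, and an $\varepsilon$-straight geodesic $c^*\in\Lambda_{g,T'}$ such that
$$\ell(c^*)\leq T+1,\qquad\rho(c^*(t),c(t))\leq R_0\quad\text{for }0\leq t\leq1/(2\varepsilon).$$
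\end{proposition}

\begin{proof}
Put $\eta=\varepsilon/(\kappa+2)$, $L=1/\varepsilon+2\kappa R'+3$ and $T_0=3L$. Fix a compact set $K$ with $GK=X$, and for each $x$ choose $k_x\in G$ with $k_x^{-1}x\in K$. To $(x,u)$ we associate the point $k_x^{-1}x$ and the function $u\circ k_x-u(x)$ on the closed $(L+R')$-neighbourhood of $K$. By the Arzel\`a--Ascoli theorem, there is a finite colouring for which equal colours imply that both data are $\eta$-close.

For $c$ as in the statement, $g=k_{c(T)}k_{c(0)}^{-1}$ then satisfies $\rho(c(T),gc(0))\leq\eta$ and
\begin{equation}\label{eq:return}
u(gx)-u(x)\geq T-\eta\qquad\text{whenever }\rho(x,c(0))\leq L+R'.
\end{equation}
Append a segment from $c(T)$ to $gc(0)$ and extend equivariantly. This gives a unit speed curve $c_0\in\Lambda_{g,T'}$ with $\A(c_0)=T'\leq T+\kappa\eta$.

Let $c'\in\Lambda_{g,T'}$ follow $c_0$ at distance $R'$, with $\A(c')<T'+\eta$. We claim that $c'$ is $\varepsilon$-straight. Choose $t_0<t_1<t_0+T'$ with $\sigma(t_0)=0$ and $\sigma(t_1)=L$. By \eqref{eq:return},
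$$e_u(c';t_i,t_i+T')\leq\varepsilon\qquad(i=0,1).$$
The function $u\circ c'$ increases by at least $L-2\kappa R'=1/\varepsilon+3$ on each of $[t_0,t_1]$ and $[t_1,t_0+T']$. By \eqref{eq:excess}, both intervals are longer than $1/\varepsilon$. So any interval $[s,t]$ of length at most $1/\varepsilon$ lies, after a shift by a multiple of $T'$, in one of the intervals $[t_i,t_i+T']$. There
$$\A(c';s,t)-d(c'(s),c'(t))\leq e_u(c';s,t)\leq\varepsilon,$$
which proves the claim.

By Lemma \ref{lem:descent}, there is a path in $\{\A<T'+\eta\}$ from $c_0$ to a critical point $c^*$. By the claim and Lemma \ref{lem:trap}, $c^*$ follows $c_0$ at distance $R'$ and is $\varepsilon$-straight. In particular it is not constant. Shift its parameter so that $\sigma(0)=0$, and apply Lemma \ref{lem:time}.
\end{proof}

\section{Axes}

\begin{convention}
In this section $\Sigma$ has finitely many closed Reeb orbits. Axes are called \emph{equal} if they differ by a time shift.
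\end{convention}

There are then finitely many $G$-orbits of axes, and finitely many axes meet a given compact set. A lift of a closed geodesic that is not a line has a non-minimizing subarc. Hence there is $\varepsilon_1>0$ with the following property:
\begin{equation}\label{eq:axis}
\begin{gathered}
\text{for $\varepsilon\leq\varepsilon_1$, every $\varepsilon$-straight geodesic in any $\Lambda_{g,T}$ is an axis,}\\
\text{traversed at a constant speed within $2\varepsilon$ of $1$.}
\end{gathered}
\end{equation}

\subsection{Distinct Axes Diverge}\label{sec:parallel}

No assumption on strips is made in this subsection. Let $\|g\|=\lim_{m\to\infty}d(o,g^mo)/m$. This number is invariant under conjugation, satisfies $\|g^k\|=k\|g\|$ for $k\geq1$, and bounds $\ell$ from below on $\Lambda_{g,T}$. If $\Lambda_{g,T}$ contains an axis, then $\|g\|=T$.

\begin{lemma}\label{lem:collapse}
Suppose that $\Lambda_{g,T}$ contains an axis, and let $C>0$. For all large $k$, every map from a disc to $\{\A\leq kT+C\}\subseteq\Lambda_{g^k,kT}$ that sends the boundary to axes is homotopic, relative to the boundary, to a map into the time shifts of a single axis.
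\end{lemma}

\begin{proof}
The minimum of $\A$ on $\Lambda_{g^k,kT}$ is $kT$. A minimizer has unit speed and all its iterates minimize length, so it is an axis. Every other critical point has length greater than $kT$.

Suppose that for infinitely many $k$ there is a critical point with $kT<\ell\leq kT+C$. Infinitely many of these project to iterates $\gamma^{m_k}$ of one closed geodesic $\gamma$. Then $m_k\|[\gamma]\|=kT$, so $m_k\to\infty$, whereas
$$0<m_k\big(\ell(\gamma)-\|[\gamma]\|\big)\leq C.$$
This is impossible. So for large $k$ there is no critical value in $(kT,kT+C]$.

In the loop space of $Q$, the minimizers form finitely many disjoint embedded circles. The negative gradient flow pushes the projected disc into a tubular neighbourhood of them, which we then retract. Now lift this homotopy.
\end{proof}

\begin{lemma}\label{lem:diverge}
\begin{enumerate}[(i)]
\item For every $r>0$ there is $\omega(r)$ with the following property. If axes $a,a'$ satisfy $\rho(a(s),a'(s'))\leq r$ and $\rho(a(t),a'(t'))\leq r$, where $t-s\geq\omega(r)$ and $t'\geq s'$, then they are equal.
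\item If $\Lambda_{g,T}$ contains an axis $a$, then $\langle g\rangle$ has infinite index in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Ad (i): Suppose not. By local finiteness, there is a fixed pair of distinct axes $a\in\Lambda_{g,T}$ and $a'\in\Lambda_{g',T'}$ with $\rho(a(t_j),a'(t'_j))\leq r$ for some $t_j,t'_j\to\infty$. The elements $g^{-\lfloor t_j/T\rfloor}g'^{\lfloor t'_j/T'\rfloor}$ lie in a finite set. Hence $g^i=g'^{i'}$ for some $i,i'>0$, and then $iT=\|g^i\|=i'T'$. So we may assume that $a,a'\in\Lambda_{g,T}$.

As $X$ is simply connected, there is a smooth homotopy $H\colon[0,1]\times\R\to X$ from $a$ to $a'$ within $\Lambda_{g,T}$. We perform it gradually, as in \cite{Ban80}. Let $\chi_s$ be the $kT$-periodic function with $\chi_s(t)=\min\{1,(s-|t|)_+\}$ for $|t|\leq kT/2$. The curves
$$t\mapsto H(\chi_s(t),t),\qquad0\leq s\leq kT/2+1,$$
join $a$ to $a'$ in $\Lambda_{g^k,kT}$. Each agrees with $a$ or $a'$ outside two unit intervals per period. Their actions are therefore at most $kT+C$, with $C$ independent of $k$. This contradicts Lemma \ref{lem:collapse}.

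Ad (ii): This is the argument of \cite{BH84}. If the index is finite, then $X/\langle g\rangle$ is a closed $n$-manifold with fundamental group $\Z$. Since $n\geq2$, it is not homotopy equivalent to a circle. Let $P=\pi_q(X)\cong H_q(X)$ be the first non-zero homotopy group of $X$. It is a finitely generated module over the Noetherian ring $\Z[g^{\pm1}]$. So it has a simple quotient, and this quotient is finite. After replacing $(g,T)$ by a multiple, we can therefore choose $\beta\in P\setminus(g-1)P$.

Represent $\beta$ by a smooth family of paths on $[0,T]$ from $a(0)$ to $a(T)$, parametrized by $D^{q-1}$ and equal to $a$ on $\partial D^{q-1}$. Continue each path by $a|_{[T,kT]}$. We get a class in $\pi_{q-1}(\Lambda_{g^k,kT},a)$ represented in $\{\A\leq kT+C\}$, with $C$ independent of $k$. By Lemma \ref{lem:collapse}, it vanishes for large $k$.

The fibre of the evaluation map $\Lambda_{g^k,kT}\to X$ has $\pi_{q-1}\cong P$, and the connecting homomorphism $\pi_q(X)\to P$ is $\pm(g^k-1)$. Hence $\beta\in(g^k-1)P\subseteq(g-1)P$, a contradiction.
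\end{proof}

\subsection{Rays and Passages}

In this subsection we assume in addition that there is no strip of width $R$. Put $R_1=R_0+1$ and $R_2=R_0+2$. A curve $c$ \textbf{runs along} an axis $a$ at distance $r$ on an interval $I$ if there is $s$ with $\rho(c(t),a(t+s))\leq r$ for all $t\in I$.

\begin{proposition}\label{prop:rays}
For every ray $c$ there is an axis $a$ with the following property. For each $W$ and all large integers $i$, the ray runs along $a$ at distance $R_1$ on $[i,i+W]$. Moreover, $\sup_{t\geq0}\rho(c(t),a(t))<\infty$.
\end{proposition}

\begin{proof}
Let $u$ calibrate $c$, and let $\varepsilon\leq\min\{\varepsilon_0,\varepsilon_1\}$ satisfy $1/(2\varepsilon)\geq\omega(2R_1)+1$. For all large integers $i$, the colour of $(c(i),u)$ recurs infinitely often. By Proposition \ref{prop:closing} and \eqref{eq:axis}, $c$ runs along some axis at distance $R_1$ on $[i,i+1/(2\varepsilon)]$. By Lemma \ref{lem:diverge}(i), this axis depends neither on $i$ nor on $\varepsilon$. Letting $\varepsilon\to0$ proves the first assertion.

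Thus $\rho(c(t),a(t+s_t))\leq R_1$ for large $t$ and suitable $s_t$. At each time, the possible values of $s_t$ differ by at most $2\kappa R_1$. Since the intervals above become arbitrarily long, $s_t=o(t)$, and so $t+s_t\to\infty$. Both $c$ and $a$ minimize, so comparing distances from a fixed large time shows that $s_t$ is bounded.
\end{proof}

For an axis $a\in\Lambda_{g,T}$ let $u_a(x)=\lim_{s\to\infty}\big(d(a(-s),x)-s\big)$. This function is dominated and satisfies $u_a(a(t))=t$ and $u_a\circ g=u_a+T$.

\begin{lemma}\label{lem:exit}
For every axis $a$ there are a different axis $b$ and a constant $C_0\geq 0$ with
\begin{equation}\label{eq:link}
d(a(s),b(t))\geq t-s-C_0\qquad\text{for all }s,t\in\R.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:diverge}(ii), there are points $y_j$ whose distance to $a(\R)$ tends to infinity. For $s_j$ large, a segment from $a(-s_j)$ to $y_j$ has $u_a$-excess at most $1/j$. Keep the part after its last point at distance $R_2$ from $a(\R)$, and move that point into a fixed compact set by a power of $g$. A subsequence converges to a ray that is calibrated by $u_a$ and stays at distance at least $R_2$ from $a(\R)$.

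The axis $b$ given by Proposition \ref{prop:rays} for this ray is therefore different from $a$, and $u_a(b(t))\geq t-C_0$ for $t\geq0$. The function $u_a(b(t))-t$ is non-increasing, so this bound holds for all $t$. Now \eqref{eq:link} follows because $u_a$ is dominated.
\end{proof}

An \textbf{$(r,W)$-passage} along $a$ is an arc in the closed $r$-neighbourhood of $a(\R)$ that starts within $r$ of $a(s)$ and ends within $r$ of $a(s')$, where $s'-s\geq W$.

\begin{lemma}\label{lem:passage}
Given $r,C,W$, there is $W'$ such that every $(r,W')$-passage along an axis $a$ with action at most $s'-s+C$ runs along $a$ at distance $R_2$ on an interval of length $W$.
\end{lemma}

\begin{proof}
We may fix $a\in\Lambda_{g,T}$. Consider counterexamples with $W'\to\infty$. Their $u_a$-excess is at most $C+2\kappa r$, and by \eqref{eq:excess} their durations tend to infinity. So they have subarcs whose durations tend to infinity and whose excesses tend to zero.

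After translation by powers of $g$, a subsequence of these subarcs converges to a ray $c$. It is calibrated by $u_a$ and stays within $r$ of $a(\R)$, so $\rho(c(t),a(t))$ is bounded. By Lemma \ref{lem:diverge}(i), the axis of $c$ in Proposition \ref{prop:rays} is $a$. Thus $c$ runs along $a$ at distance $R_1$ for time $W$. The approximating arcs then do so at distance $R_2$, a contradiction.
\end{proof}

\section{Main Theorem}

\subsection{Examples}\label{sec:examples}

Let $\mathcal M\subseteq\Sigma$ be the compact invariant set formed by the orbits that lift to lines. The hypothesis of the Main Theorem holds in each of the following cases:
\begin{enumerate}[i)]
\item the Reeb flow is expansive on $\mathcal M$, for instance if $\mathcal M$ is hyperbolic;
\item $\mathcal M$ has totally disconnected local cross-sections;
\item lines at finite Hausdorff distance are at uniformly bounded distance.
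\end{enumerate}

Ad i): The lines of a strip of small width along $c$ are almost tangent to $c(\R)$. By connectedness they have the orientation of $c$. Their orbits therefore stay close to that of $c$ for all time, up to a time change. Ad ii): The space of lines modulo time shifts is then totally disconnected, so every strip has width zero. Case iii) is clear.

Every closed $Q$ with $n\geq3$ has a Riemannian metric as in i). Let $H\subseteq Q$ be a handlebody that carries $\pi_1(Q)$. Using a Schottky group, choose a metric that is hyperbolic on $H$ and on an outer collar $\partial H\times[0,2]$, with $H$ convex. Multiply lengths by a smooth function $f\geq1$ that equals $1$ on $H$ and a large constant beyond $\partial H\times\{1\}$.

Projection to $H$ shortens arcs in the collar. The preimage of $H$ in $X$ is connected and quasi-isometric to $X$, so excursions beyond the collar can be replaced by much shorter paths in $H$. Hence all lines lie over $H$, where the curvature is $-1$.

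\subsection{Proof of the Main Theorem}

We will use the following \textbf{block decomposition}. A finite interval of integers coloured with $p$ colours splits into at most $p$ blocks of consecutive integers, each beginning and ending with the same colour. Indeed, end the first block at the last occurrence of the first colour, and repeat.

\begin{proof}[Proof of the growth estimate]
Suppose that $\mathcal N_\Sigma(T)=O(e^{\lambda T})$ for some $\lambda\geq0$. Fix a compact set $K$ with $GK=X$. Let $\Gamma_T$ be the set of $g\in G$ that translate, by a length in $(0,T+1]$, some geodesic passing within $R_0$ of $K$. A prime closed geodesic of length $\tau$ has $O(\tau)$ lifts passing within $R_0$ of $K$, and each contributes at most $(T+1)/\tau$ elements. Hence $\#\Gamma_T=O((T+1)e^{\lambda T})$.

Let $k\in G$ satisfy $d(o,ko)\leq T$, and let $c$ be a segment from $o$ to $ko$. Colour each integer time $i$ by the colour of $(c(i),d(o,\cdot))$ from Proposition \ref{prop:closing} with $\varepsilon=\varepsilon_0$. Choose $k_i\in G$ with $c(i)\in k_iK$.

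For a block $[i,j]$ with $j-i\geq T_0$, the Closing Lemma gives $g$ with $k_i^{-1}gk_i\in\Gamma_{j-i}$ and $(gk_i)^{-1}k_j\in E$, where $E\subseteq G$ is a fixed finite set. Hence $k_i^{-1}k_j\in\Gamma_{j-i}E$. The short blocks, the steps between blocks and the two ends contribute factors from a fixed finite set.

The number of blocks is bounded, and their lengths add up to at most $T$. So the number of possible $k$ is at most $e^{\lambda T}$ times a polynomial in $T$. This gives $h_{\mathrm{vol}}\leq\lambda$.
\end{proof}

\begin{proof}[Proof that there are infinitely many orbits]
Suppose that there are only finitely many.

\emph{Step 1: chains of axes.} Since $X$ is non-compact, it contains a ray. By Proposition \ref{prop:rays} it contains an axis. There are finitely many $G$-orbits of axes, so repeated use of Lemma \ref{lem:exit} produces a cycle. That is, there are axes $a_i\in\Lambda_{g_i,T_i}$ and elements $k_i\in G$, for $i\in\Z/m\Z$, such that $a_i$ and $k_ia_{i+1}$ are distinct and satisfy \eqref{eq:link} with a common $C_0$.

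A \emph{chain} consists of $g\in G$, a number $T\in\R$ and parametrized axes $(\alpha_i)_{i\in\Z}$ such that:
\begin{itemize}
\item $\alpha_{i+m}(t+T)=g\alpha_i(t)$;
\item $\alpha_i$ and $\alpha_{i+1}$ are distinct and satisfy \eqref{eq:link}.
\end{itemize}
A curve $c\in\Lambda_{g,T'}$, with any $T'$, is \emph{$(r,W)$-admissible} for the chain if one of its periods contains successive non-overlapping $(r,W)$-passages along $\alpha_1,\dots,\alpha_m$.

Let $s_i,s_i'$ be the parameters of these passages, and put $s_{m+1}=s_1+T$. The $i$-th passage has length at least $s_i'-s_i-2\kappa r$. By \eqref{eq:link}, the arc from there to the next passage has length at least $s_{i+1}-s_i'-C_0-2\kappa r$. With $C(r)=m(C_0+4\kappa r)$, we conclude that
\begin{equation}\label{eq:lower}
\ell(c)\geq T-C(r),\qquad\A(i\text{-th passage})\leq s_i'-s_i+\big(\A(c)-T\big)+C(r).
\end{equation}

\emph{Step 2: renormalized length.} Let $E(W)$ be the infimum of $\ell(c)-T$ over all chains and all $(R_2,W)$-admissible curves. It is non-decreasing in $W$, and it is bounded below by \eqref{eq:lower}.

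It is also bounded above. Follow $a_1$ for time $NT_1$, then cross to $g_1^Nk_1a_2(0)$ along a segment, then follow $g_1^Nk_1a_2$ for time $NT_2$, and so on. The axes used, shifted by the time already spent on the earlier ones, form a chain with
$$g=g_1^Nk_1\cdots g_m^Nk_m,\qquad T=N\textstyle\sum_iT_i.$$
The curve is $(R_2,W)$-admissible for large $N$, and its length is $T+\sum_id(a_i(0),k_ia_{i+1}(0))$. So $E_\infty=\lim_{W\to\infty}E(W)$ is finite.

Fix $\varepsilon=\min\{\varepsilon_0,\varepsilon_1\}$. Choose $W\geq\max\{1/\varepsilon,\omega(R_2)\}$ with $E(W)\geq E_\infty-\varepsilon/3$. Put $r=R_2+R'$, and let $W'$ be given by Lemma \ref{lem:passage} for the triple $(r,\,E_\infty+1+C(r),\,3W)$. Choose a chain and a unit speed $(R_2,W')$-admissible curve $c_0\in\Lambda_{g,T'}$ with
$$\A(c_0)=\ell(c_0)\leq T+E_\infty+\varepsilon/3.$$

\emph{Step 3: $c_0$ is trapped.} Let $c$ follow $c_0$ at distance $R'$, with $\A(c)<T+E_\infty+2\varepsilon/3$. We claim that $c$ is $\varepsilon$-straight.

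Let $[p,q]$ be the time interval of a passage of $c_0$. Consider the first time at which $\sigma=q$ and the last earlier time at which $\sigma=p$. Between these times $c$ makes an $(r,W')$-passage along the same axis. These passages are ordered and do not overlap, so $c$ is $(r,W')$-admissible. By \eqref{eq:lower} and Lemma \ref{lem:passage}, the $i$-th passage contains an interval $I_i$ of length $3W$ on which $c$ runs along $\alpha_i$ at distance $R_2$.

Now let $0\leq t-s\leq1/\varepsilon$. Replace $c|_{[s,t]}$, and its translates by multiples of $T'$, by minimizing geodesics. Since $1/\varepsilon\leq W$ and $3W\leq T'$, a subinterval of length $W$ of each $I_i$ is left untouched. So the new curve is $(R_2,W)$-admissible, and
$$T+E_\infty-\varepsilon/3\ \leq\ \A(c)-\A(c;s,t)+d(c(s),c(t)).$$
Thus $\A(c;s,t)\leq d(c(s),c(t))+\varepsilon$, as claimed.

\emph{Step 4: conclusion.} By Lemma \ref{lem:descent}, there is a path in $\{\A<T+E_\infty+2\varepsilon/3\}$ from $c_0$ to a critical point $c^*$. By Step 3 and the Trapping Lemma, $c^*$ follows $c_0$ at distance $R'$. Hence $c^*$ is $\varepsilon$-straight, and by \eqref{eq:axis} it traverses an axis. By Step 3 again, it runs along each $\alpha_i$ at distance $R_2$ for time $3W\geq\omega(R_2)$. Lemma \ref{lem:diverge}(i) shows that this axis equals both $\alpha_1$ and $\alpha_2$. These are distinct, which is the desired contradiction.
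\end{proof}

\subsection{Positive First Betti Number}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
The last sentence of the theorem follows from the argument for example i). Suppose, then, that for each of the finitely many $\phi$-minimal closed geodesics some width does not occur along its lifts. The second part of Lemma \ref{lem:trap} applies to each of them. Let $R'$ be an upper bound for the corresponding constants in \eqref{eq:constants}.

Scale $\phi$ so that the supremum of $\phi/\ell$ over all loops is $1$. Then
$$u(x)=\inf_{g\in G}\big(\phi(g)+d(go,x)\big)$$
is finite and dominated, and $u\circ g=u+\phi(g)$. Excess will refer to $u$, and it is $G$-invariant. On $\Lambda_{g,T}$, the excess per period is $e=\A-\phi(g)$. The lifts of the $\phi$-minimal closed geodesics are calibrated by $u$. We call them \emph{$\phi$-axes}.

The function $u$ fixes the direction of every $\phi$-axis, so Lemma \ref{lem:diverge}(i) gives the following for each $r$:
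\begin{equation}\label{eq:overlap}
\begin{gathered}
\text{on the set of points within $r$ of two given distinct $\phi$-axes,}\\
\text{the oscillation of $u$ is at most a constant $B(r)$.}
\end{gathered}
\end{equation}
By \eqref{eq:excess}, an arc of bounded excess can stay in such a set only for a bounded time.

\emph{Step 1: arcs of bounded excess.} Choose $\varepsilon$ small enough for Lemma \ref{lem:trap}, and smaller than $\ell-\phi$ on every prime closed geodesic that is not $\phi$-minimal. Put $\eta=\varepsilon/(2\kappa+2)$.

Consider an arc of excess at most $\eta$ and duration at least $1/\varepsilon$ whose endpoints project to $\eta$-close points of $Q$. Close it up by a segment, to get $c\in\Lambda_{g,T}$ with $e(c)<\varepsilon$. All curves in $\{e<\varepsilon\}\subseteq\Lambda_{g,T}$ are $\varepsilon$-straight. Lemma \ref{lem:descent} joins $c$ within this set to a critical point, which must traverse a $\phi$-axis. By Lemma \ref{lem:trap}, applied to the reversed path, the arc lies within $R'$ of that axis.

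Now take any arc of excess at most $C$ and cut it into at most $\lceil C/\eta\rceil$ arcs of excess at most $\eta$. Colour integer times by a finite partition of $Q$ into sets of diameter at most $\eta$, and use the block decomposition. We obtain $N=N(C)$ such that:
\begin{equation}\label{eq:pieces}
\begin{gathered}
\text{every arc of excess at most $C$ splits into at most $N$ pieces, each of which}\\
\text{has duration at most $1/\varepsilon$ or stays within $R'$ of a $\phi$-axis.}
\end{gathered}
\end{equation}
By the scaling of $\phi$, there are arbitrarily long arcs of excess at most $1$. So there is a $\phi$-axis $a\in\Lambda_{g_0,T_0}$.

\emph{Step 2: the maximal number of turns.} A \emph{$W$-visit} to a $\phi$-axis is a time interval of length $W$ during which a curve stays within $R'$ of it. We say that $c\in\Lambda_{g,T}$ makes \emph{$m$ $W$-turns} if one period contains successive non-overlapping $W$-visits to $\phi$-axes $\alpha_1,\dots,\alpha_m$ with $\alpha_i\neq\alpha_{i+1}$ for all $i$. Here $\alpha_{i+m}=g\alpha_i$.

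The stabilizer of $a$ is cyclic, so Lemma \ref{lem:diverge}(ii) gives $k\in G$ with $ka\neq a$. Follow $a$ on $[0,jT_0]$ and then cross to $g_0^jka(0)$ along a segment. The resulting periodic curve makes one $jT_0$-turn, and its excess does not depend on $j$. Fix a larger number $C$, and let $N=N(C)$. From now on all periodic curves satisfy $e<C$.

For large $W$, each $W$-visit shares a long interval with one of the pieces in \eqref{eq:pieces}. By \eqref{eq:overlap}, the visit and the piece have the same axis. Hence no curve makes more than $N$ $W$-turns.

Let $m\geq1$ be the largest number such that, for every $W$, some curve makes $m$ $W$-turns. Choose $W_1>1/\varepsilon$ so large that:
\begin{itemize}
\item no curve makes more than $m$ $W_1$-turns;
\item no arc of excess at most $C$ stays within $R'+1$ of two distinct $\phi$-axes for time $W_1$.
\end{itemize}

\emph{Step 3: the turns persist.} Let $W$ be large, and let $c_0\in\Lambda_{g,T}$ make $m$ $W$-turns with axes $\alpha_i$. Let $U\subseteq\{e<C\}\subseteq\Lambda_{g,T}$ be the set of curves that make $m$ $W_1$-turns with the same axes. We claim that every $c\in U$ makes $m$ $(NW_1)$-turns with these axes.

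Consider the gap between the visits of $c$ to $\alpha_i$ and $\alpha_{i+1}$. By the choice of $W_1$, any $W_1$-visit in the gap is to one of these two axes. By \eqref{eq:pieces}, every subinterval of length $NW_1$ contains such a visit. So, throughout the gap, $c$ is within $D$ of $\alpha_i$ or of $\alpha_{i+1}$, where $D\geq R'$ does not depend on $W$ or $c$.

Let $q_i$ be the first time in the gap at which $c$ is within $D$ of $\alpha_{i+1}$. Let $p_{i+1}$ be the last time in the gap at which it is within $D$ of $\alpha_i$. At both times $c$ is within $D$ of both axes, and $q_i\leq p_{i+1}$. On $[p_i,q_i]$, the curve stays within $D$ of $\alpha_i$.

The same construction applies to the gaps between the $W$-visits of $c_0$, and there it gives intervals of length at least $W$. By \eqref{eq:overlap}, the increase of $u$ on $[p_i,q_i]$ differs by at most $2B(D)$ between $c$ and $c_0$. By \eqref{eq:excess}, $q_i-p_i$ therefore tends to infinity with $W$, uniformly in $c\in U$. By \eqref{eq:pieces}, the interval $[p_i,q_i]$ contains a visit of length $(q_i-p_i)/N$. For large $W$ this length exceeds $NW_1$, and the visit is to $\alpha_i$ by \eqref{eq:overlap}. This proves the claim.

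\emph{Step 4: conclusion.} Let $c'\in\{e<C\}$ be uniformly $1$-close to some $c\in U$. By Step 3, it stays within $R'+1$ of each $\alpha_i$ in turn, for time $NW_1$. By \eqref{eq:pieces}, each of these intervals contains a $W_1$-visit, and by the choice of $W_1$ that visit is to $\alpha_i$. So $c'\in U$. Hence $U$ is open and closed in $\{e<C\}$.

By Lemma \ref{lem:descent}, $U$ contains a critical point $c^*$. Its length tends to infinity with $W$, while $\ell(c^*)-\phi(g)<C$. There are only finitely many prime closed geodesics, so for large $W$ the curve $c^*$ traverses a $\phi$-axis. It makes $W_1$-visits to $\alpha_1$ and to $\alpha_2$, so by the choice of $W_1$ this axis equals both. This contradicts $\alpha_1\neq\alpha_2$.
\end{proof}

\end{document}
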